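\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}

\title{The possible rates of convergence of the Yamabe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets of polynomial rates can occur among the Yamabe flows converging to a given metric. On any closed manifold of dimension $n\geq3$ admitting positive scalar curvature, they are exactly the finite subsets of $\{1\}\cup(\QQ\cap(0,\frac12])$ that contain $1$ if they meet $(\frac13,\frac12)$. If $n\leq24$, only finitely many rates occur in each conformal class. If $n\geq25$, every such manifold has a smooth conformal class in which all possible rates occur. The constructions rest on the fact that every finite jet of order at least three arises in a Lyapunov--Schmidt reduction of the Yamabe problem.
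\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed connected manifold with $n\geq 3$, and put $N=\frac{2n}{n-2}$. This article concerns the speed at which a solution of the volume-normalized Yamabe flow
\[
\frac{\partial g}{\partial t}=-(R_g-r_g)g
\]
approaches its limit $g_\infty$, where $r_g$ is the mean of the scalar curvature $R_g$. For the convergence itself see \cite{Ye,Br05,Br07}. If $R_{g_\infty}\leq0$ the convergence is exponential \cite{Ye}, so the question is one about positive scalar curvature.

Carlotto, Chodosh and Rubinstein \cite{CCR} proved that
\begin{equation}\label{eq:CCR}
\|g(t)-g_\infty\|_{C^{2,\alpha}}\leq C(1+t)^{-\delta}
\end{equation}
for some $\delta>0$ depending on $g_\infty$, and that the convergence is exponential if $g_\infty$ is integrable. Under the positivity condition $AS_p$ of Adams and Simon \cite{AS}, where $p\geq3$ is an integer, they constructed a flow converging exactly like $t^{-1/(p-2)}$. Their examples have $p=3$ and, in view of \cite{Frank}, $p=4$.

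Let us call $\delta>0$ a \emph{rate} of the constant scalar curvature metric $g_\infty$ if some Yamabe flow satisfies
\[
C^{-1}t^{-\delta}\leq\|g(t)-g_\infty\|_{C^{2,\alpha}}\leq Ct^{-\delta}\qquad\text{for large }t.
\]
We write $\cR(g_\infty)$ for the set of rates. Choi and Hung \cite{CH1,CH2}, building on the work of Kurdyka, Mostowski and Parusi\'nski \cite{KMP}, showed that every flow which converges more slowly than exponentially has a rate, and that $\cR(g_\infty)$ is a finite subset of $\QQ\cap(0,1]$. This leaves two questions. Which rates actually occur? And can the exponent in \eqref{eq:CCR} be chosen in terms of the conformal class, which, unlike $g_\infty$, is known from the initial metric? We answer both.

\subsection{Main results}
Our first theorem classifies the sets $\cR(g_\infty)$.

\begin{theo}\label{theo:rates}
Assume that $M$ admits a metric of positive scalar curvature. A set $S\subset(0,\infty)$ equals $\cR(g_\infty)$ for some constant scalar curvature metric $g_\infty$ on $M$ if and only if
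\begin{enumerate}
\item $S$ is a finite subset of $\{1\}\cup\big(\QQ\cap(0,\frac12]\big)$, and
\item $1\in S$ if $S$ meets the interval $(\frac13,\frac12)$.
\end{enumerate}
\end{theo}

Thus each such manifold carries Yamabe flows with arbitrarily small rates, and with rates such as $\frac25$ that are not of the form $\frac1{p-2}$, while no Yamabe flow converges like $t^{-2/3}$. Finiteness and rationality are due to Choi and Hung. The gap $(\frac12,1)$, condition (2) and the sufficiency of the conditions are what we add.

The answer to the second question depends on the dimension. Let $\cR([g])$ be the union of the sets $\cR(g_\infty)$ over all constant scalar curvature metrics conformal to $g$.

\begin{theo}\label{theo:class}
Assume that $M^n$ admits a metric of positive scalar curvature.
\begin{enumerate}
\item If $n\leq24$, then $\cR([g])$ is finite for every smooth metric $g$ on $M$.
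\item If $n\geq25$, there is a smooth metric $g$ on $M$ with $\cR([g])=\{1\}\cup\big(\QQ\cap(0,\frac12]\big)$.
\end{enumerate}
In particular, the exponent in \eqref{eq:CCR} can always be chosen to depend only on the conformal class if and only if $n\leq24$.
\end{theo}

Part (1) uses the compactness theorem of Khuri, Marques and Schoen \cite{KMS}, and through it the positive mass theorem. The latter is classical if $n\leq7$ or $M$ is spin; see \cite{SY,BW} for the general case. No other result below depends on it.

Both existence statements come from the following theorem. Roughly, $g_\infty$ has \emph{type $(P,m)$} if a Lyapunov--Schmidt reduction of the energy at $g_\infty$ equals $P+O(|x|^{m+1})$; see Definition \ref{defi:type}.

\begin{theo}\label{theo:jets}
Assume that $M^n$ admits a metric of positive scalar curvature. Let $P$ be a real polynomial in any number of variables with $P=O(|x|^3)$ at the origin, and let $m\geq\max\{3,\deg P\}$. Then $M$ carries a smooth metric of type $(P,m)$. If $n\geq25$, any countable collection of such types is realized within a single smooth conformal class.
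\end{theo}

Pol\'a\v cik and Dancer--Pol\'a\v cik \cite{Pol,DP} realized arbitrary jets in scalar parabolic equations by choosing the nonlinearity. Here the nonlinearity is fixed and only the metric may vary. We perturb bubbles as in Ambrosetti--Malchiodi \cite{AM}, Brendle \cite{Br08} and Brendle--Marques \cite{BM}. Solutions with several bubbles were built in \cite{BeM}, and with unboundedly many by Gong and Li \cite{GL}. Those constructions produce critical points, whereas we must prescribe how degenerate they are. We do not control the other constant scalar curvature metrics in our conformal classes, so we do not determine which finite sets occur as $\cR([g])$.

\subsection{Outline of the constructions}
\ \smallskip

\noindent{\it Step 1.} For each set $S$ as in Theorem \ref{theo:rates} we write down a pair $(P,m)$ such that every metric of this type has $\cR(g_\infty)=S$.

\noindent{\it Step 2.} We place many bubbles of width $\lambda$ in a flat ball. Near each one we perturb the metric so that its energy changes at order $\lambda^{n-2}$, the order at which bubbles interact. When $n\geq25$ this can be done with a perturbation that is small in $C^\infty$. We only need the energy of one bubble, as a function of its scale, to have a fold singularity.

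\noindent{\it Step 3.} Near the fold, each bubble contributes a cubic polynomial in one variable, and the variables are coupled by the Green function. Grouping bubbles into multipoles makes the coupling an arbitrary quadratic form. Eliminating auxiliary variables then gives every polynomial.

\noindent{\it Step 4.} Steps 2 and 3 are approximations. We carry them out in families and remove the error by a fixed point argument, as in Colin de Verdi\`ere's construction of multiple eigenvalues \cite{CdV}. For $n\geq 25$ we do this in infinitely many balls at once.

\subsection{Structure of the article}
Section \ref{sec:prelim} sets up finite-dimensional reductions. Section \ref{sec:restr} proves the necessity in Theorem \ref{theo:rates} and Theorem \ref{theo:class}(1). Section \ref{sec:flows} contains Step 1. In Section \ref{sec:metrics} we prove Theorem \ref{theo:jets} and deduce the remaining statements. The energy expansion and the fold used there are established in Appendices \ref{app:energy} and \ref{app:fold}.

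\section{Definitions and preliminaries}\label{sec:prelim}

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. Put $c_n=\frac{n-2}{4(n-1)}$, $L_g=-\Delta_g+c_nR_g$, and
\[
E_g(u)=\int_M\Big(\frac12uL_gu-\frac1Nu^N\Big)dV_g,\qquad u>0 .
\]
The $L^2$ gradient is $\nabla E_g(u)=L_gu-u^{N-1}$, which vanishes exactly when $u^{N-2}g$ has scalar curvature $1/c_n$. Moreover $E_{w^{N-2}g}(u)=E_g(wu)$. Scaling does not affect rates, so we normalize a limit metric of positive scalar curvature by $R_\infty:=R_{g_\infty}=1/c_n$, and write $E=E_{g_\infty}$. The Hessian of $E$ at $1$ is $-\Delta_{g_\infty}-(N-2)$. Its kernel is denoted by $\Lambda_0$.

\begin{lemm}\label{lemm:local}
The Yamabe flows converging to $g_\infty$ correspond to the solutions of
\begin{equation}\label{eq:flow}
\partial_tu=-u^{2-N}\nabla E(u)
\end{equation}
converging to $1$. The correspondence preserves rates and exponential convergence.
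\end{lemm}

\begin{proof}
Up to a constant rescaling of time, \eqref{eq:flow} says that $\tilde g=u^{N-2}g_\infty$ solves $\partial_\tau\tilde g=-(R_{\tilde g}-R_\infty)\tilde g$. If $g(t)$ is a Yamabe flow, then $\tilde g=g/b$ with $d\tau=dt/b$ solves this equation exactly when $b'=r_gb-R_\infty$. Since $r_g$ decreases to $R_\infty$, the only bounded solution is
\[
b(t)=R_\infty\int_t^\infty\exp\Big(-\int_t^sr_g\Big)ds\in\big[R_\infty/r_{g(t)},1\big].
\]
As $g_\infty$ is critical for $r_g$ among conformal metrics of its volume, $1-b\lesssim\|g(t)-g_\infty\|_{C^{2,\alpha}}^2$. Hence $\tau/t\to1$, and $g$ and $\tilde g$ are at comparable distances from $g_\infty$. The inverse correspondence is given by $b=(\Vol g_\infty/\Vol\tilde g)^{2/n}$.
\end{proof}

Convergence in $C^{2,\alpha}$ implies smooth convergence by parabolic regularity. Written for $u-1$, equation \eqref{eq:flow} belongs to the class treated in \cite{CH2}, which gives the following.

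\begin{theo}[{\cite[Theorem 2.3]{CH2}}]\label{theo:CH}
If a solution of \eqref{eq:flow} converges to $1$, but not exponentially, there is a rational $\delta\in(0,1]$ such that $t^\delta(u(t)-1)$ converges in $C^\infty$ to a nonzero function.
\end{theo}

We need a form of the Lyapunov--Schmidt reduction that can be iterated.

\begin{defi}\label{defi:type}
A \emph{reduction} of $E_g$ over an open set $\Omega\subset\RR^k$ consists of a smooth map $\Psi$ from $\Omega$ to the positive functions in $C^{2,\alpha}(M)$, and an $\RR^k$-valued map $\pi$ defined near its image, such that
\begin{itemize}
\item $\pi(u)$ is a smooth function of finitely many integrals of $u$ against smooth densities;
\item $\pi\circ\Psi=\mathrm{id}$, and $\Psi(x)$ is a critical point of $E_g|_{\pi^{-1}(x)}$ whose Hessian has trivial null space.
\end{itemize}
We call $f=E_g\circ\Psi$ the \emph{reduced function}. A \emph{reduction at $g_\infty$} is a reduction of $E$ with $\Psi(0)=1$; in this case we subtract a constant from $E$ so that $f(0)=0$. The metric $g_\infty$ has \emph{type $(P,m)$} if some reduction at $g_\infty$ has $f=cP+O(|x|^{m+1})$ with $c>0$.
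\end{defi}

For any reduction,
\begin{equation}\label{eq:grad}
\nabla E_g(\Psi(x))=d\pi_{\Psi(x)}^*\nabla f(x),
\end{equation}
so critical points of $f$ give constant scalar curvature metrics. By conformal covariance we obtain a reduction at each of them. We will use three standard facts.
\begin{enumerate}
\item[(R1)] The usual reduction at $g_\infty$, in which $\pi(u)$ is the projection of $u-1$ to $\Lambda_0$, has a real analytic reduced function $F$ with $F=O(|x|^3)$; see \cite[\S2]{CH2}.
\item[(R2)] The derivative of $(u,\theta)\mapsto(\nabla E_g(u)-d\pi_u^*\theta,\pi(u))$ at $(\Psi(x),\nabla f(x))$ is injective and Fredholm of index zero. It is therefore invertible, in H\"older and in Sobolev spaces. By the implicit function theorem, a reduction persists over compact subsets of $\Omega$ under $C^\infty$-small changes of $g$, and $f$ depends continuously on $g$ in $C^\infty$. This holds uniformly for compact families.
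\item[(R3)] If $f=f(x,y)$ and $y(x)$ is a smooth family of nondegenerate critical points of $f(x,\cdot)$, then $f(x,y(x))$ is again a reduced function. Indeed, the Hessian on the new fibre is the direct sum of the old one and $\partial_y^2f$. We call this \emph{eliminating} $y$.
\end{enumerate}

\begin{lemm}\label{lemm:near}
Fix a reduction at $g_\infty$ and put $x=\pi(u)$, $w=u-\Psi(x)$. For $u$ near $1$ in $C^{2,\alpha}$,
\[
\|w\|_{H^2}+|\nabla f(x)|\asymp\|\nabla E(u)\|_{L^2},\qquad|E(u)-f(x)|\lesssim\|\nabla E(u)\|_{L^2}^2 .
\]
\end{lemm}

\begin{proof}
By \eqref{eq:grad}, as $u\to1$ we have in $L^2$
\begin{equation}\label{eq:near}
\nabla E(u)=d\pi_1^*\nabla f(x)-(\Delta+N-2)w+o\big(\|w\|_{L^2}+|\nabla f(x)|\big).
\end{equation}
Also $d\pi_1w=o(\|w\|_{L^2})$, because $\pi(u)=\pi(\Psi(x))$. The invertibility in (R2) gives the first claim. The second follows from $E(u)-f(x)=\langle\nabla E(\Psi(x)),w\rangle+O(\|w\|_{H^1}^2)$.
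\end{proof}

\begin{lemm}\label{lemm:center}
Fix a reduction at $g_\infty$ with $f=O(|x|^3)$. There are a symmetric positive definite matrix $B$ and a $C^1$ differential equation near $0\in\RR^k$ of the form
\begin{equation}\label{eq:ODE}
x'=-B\nabla f(x)+o(|\nabla f(x)|)\qquad(x\to0)
\end{equation}
with the following property: if it has a solution with $|x(t)|\asymp t^{-\delta}$, then $\delta\in\cR(g_\infty)$.
\end{lemm}

\begin{proof}
Differentiating \eqref{eq:grad} at $0$ shows that $d\Psi_0(\RR^k)\subset\Lambda_0$, and nondegeneracy gives $\Lambda_0\cap\ker d\pi_1=0$. So $d\pi_1:\Lambda_0\to\RR^k$ is an isomorphism.

For large $s$, the right side of \eqref{eq:flow} is a smooth map $H^{s+2}\to H^s$ near $1$. Its derivative $\Delta+N-2$ is self-adjoint with compact resolvent. The center manifold theorem for quasilinear equations in Hilbert spaces \cite[Chapter 2]{HI} therefore gives a locally invariant $C^2$ submanifold of $H^{s+2}$ through $1$, with tangent space $\Lambda_0$ there. On it $x=\pi(u)$ is a chart, and $\|u-1\|_{C^{2,\alpha}}\asymp|x|$.

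Let $\Pi$ be the orthogonal projection to $\Lambda_0$. On the center manifold $\partial_tu$ is a tangent vector, so $\partial_tu=\Pi\partial_tu+o(\|\partial_tu\|_{L^2})$. By Lemma \ref{lemm:near} and \eqref{eq:near}, this equals $-\Pi d\pi_1^*\nabla f+o(|\nabla f|)$. Applying $d\pi_u$ gives \eqref{eq:ODE} with $B=d\pi_1\Pi\, d\pi_1^*$.
\end{proof}

\section{Critical exponents and the rate of convergence}\label{sec:restr}

The following is a variant of the characteristic exponents of \cite[\S4]{KMP}.

\begin{defi}
Let $f$ be smooth near $0\in\RR^k$ with $f(0)=0$. A number $\ell$ is a \emph{critical exponent} of $f$ if there are nonzero points $x_j\to0$ with $f(x_j)\asymp|x_j|^\ell$ and $|\nabla f(x_j)|\lesssim|x_j|^{\ell-1}$. In particular $f(x_j)>0$.
\end{defi}

\begin{lemm}\label{lemm:exp}
If $\delta\in\cR(g_\infty)$, then $\ell=2+1/\delta$ is a critical exponent of the reduced function of every reduction at $g_\infty$.
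\end{lemm}

\begin{proof}
Let $u$ solve \eqref{eq:flow} with rate $\delta$ and put $e(t)=E(u(t))$. Then $-e'\asymp\|\nabla E\|_{L^2}^2\asymp\|\partial_tu\|_{L^2}^2$. Theorem \ref{theo:CH} and the Cauchy--Schwarz inequality give
\[
t^{-\delta}\lesssim\|u(t)-u(2t)\|_{L^2}\lesssim(te(t))^{1/2}.
\]
The analytic function $F$ of (R1) satisfies the Bochnak--\L ojasiewicz inequality $|F|\lesssim|x||\nabla F|$; see \cite[\S4]{KMP}. By Lemma \ref{lemm:near}, $e\lesssim t^{-\delta}\|\nabla E\|_{L^2}$, so $(1/e)'\gtrsim t^{2\delta}$. Altogether $e\asymp t^{-1-2\delta}$.

Hence there are times $t_j\in[j,2j]$ at which $\|\nabla E\|_{L^2}\lesssim t_j^{-1-\delta}$. For any reduction, Lemma \ref{lemm:near} shows that $x_j=\pi(u(t_j))$ satisfies $|x_j|\asymp t_j^{-\delta}$, $f(x_j)\asymp t_j^{-1-2\delta}$ and $|\nabla f(x_j)|\lesssim t_j^{-1-\delta}$.
\end{proof}

We also need \cite[Theorem 2]{CCR} for our reductions. We include the short proof.

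\begin{lemm}\label{lemm:AS}
Suppose a reduction at $g_\infty$ has $f=f_p+O(|x|^{p+1})$, where $f_p$ is homogeneous of degree $p\geq3$ and takes a positive value. Then $\frac1{p-2}\in\cR(g_\infty)$.
\end{lemm}

\begin{proof}
After a linear change of variables, $B=I$ in \eqref{eq:ODE}. In polar coordinates,
\[
r'=-r^{p-1}(pf_p(\theta)+o(1)),\qquad\theta'=-r^{p-2}(\nabla_\theta f_p+o(1)).
\]
Let $c\in(0,\max f_p)$ be a regular value of $f_p$ on the unit sphere. For small $r_0$ the set $\{f_p(\theta)\geq c,\ 0<r\leq r_0\}$ is forward invariant, and $-r'\asymp r^{p-1}$ on it.
\end{proof}

The finiteness in the next statement is the argument of \cite[\S4]{KMP}, with the base point as an extra parameter.

\begin{prop}\label{prop:finite}
Let $F$ be real analytic near a closed ball in $\RR^k$, and put $F_a(x)=F(a+x)-F(a)$. As $a$ ranges over the ball, only finitely many rational numbers occur as critical exponents of the functions $F_a$. If $\ell$ is a rational critical exponent of $F_a$, and $F_a$ vanishes to order exactly $p$, then $\ell=p$ or $\ell\geq p+1$.
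\end{prop}

\begin{proof}
We use the globally subanalytic sets \cite{vdDM}. They are closed under first order definitions, admit curve selection by Puiseux arcs, and in $\RR$ they are finite unions of points and intervals.

Let $X_{a,K}=\{x:F_a(x)>0,\ |x||\nabla F_a(x)|\leq KF_a(x)\}$. Suppose $\gamma$ is a Puiseux arc in $X_{a,K}$ tending to $0$, parametrized by $r=|\gamma|$. Then $F_a(\gamma)=cr^\ell+\cdots$ with $c>0$ and $\ell\in\QQ$, and $r\gamma'=\gamma+o(r)$. Differentiating gives
\begin{equation}\label{eq:euler}
\gamma\cdot\nabla F_a(\gamma)=(\ell+o(1))F_a(\gamma).
\end{equation}
Let $\Lambda$ be the set of all limit values of $x\cdot\nabla F_a/F_a$ as $x\to0$ in $X_{a,K}$, for all $a$ and $K$. It is globally subanalytic. By curve selection and \eqref{eq:euler} it is contained in $\QQ$, so it is finite.

If $\ell$ is a rational critical exponent of $F_a$, curve selection gives an arc on which $F_a\asymp r^\ell$ and $|\nabla F_a|\lesssim r^{\ell-1}$. It lies in some $X_{a,K}$, so $\ell\in\Lambda$. Finally $x\cdot\nabla F_a-pF_a=O(|x|^{p+1})$ by Euler's identity, so \eqref{eq:euler} gives $(\ell-p+o(1))r^\ell=O(r^{p+1})$.
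\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{theo:rates}]
If $R_{g_\infty}\leq0$ there are no rates. Otherwise, let $F$ be as in (R1). By Theorem \ref{theo:CH} and Lemma \ref{lemm:exp}, each rate $\delta$ gives a rational critical exponent $\ell=2+1/\delta$ of $F$. There are finitely many of these. If there is one, then $F$ has finite order $p\geq3$, and $\ell=p$ or $\ell\geq p+1$. Hence $\ell=3$ or $\ell\geq4$, which is (1). If $4<\ell<5$, then $p=3$. A nonzero cubic form takes a positive value, so $1\in\cR(g_\infty)$ by Lemma \ref{lemm:AS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:class}(1)]
There are no rates if $L_g$ is not positive. There are none in the class of the round sphere either, since its critical points are integrable \cite[Theorem 1]{CCR}. In the remaining cases, the positive solutions of $L_gu=u^{N-1}$ form a compact subset of $C^{2,\alpha}$ when $n\leq24$ \cite{KMS}. By Lemma \ref{lemm:near}, all solutions near a given one have the form $\Psi(a)$, where $\Psi$ is the reduction (R1) at that solution. The reduced function at $\Psi(a)$ is $F_a$. By Lemma \ref{lemm:exp} and Proposition \ref{prop:finite}, these solutions have finitely many rates in total. Compactness finishes the proof.
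\end{proof}

\section{Yamabe flows with prescribed rates}\label{sec:flows}

This section is devoted to the following statement.

\begin{prop}\label{prop:poly}
If $S$ satisfies (1) and (2) of Theorem \ref{theo:rates}, there is a pair $(P,m)$ as in Theorem \ref{theo:jets} such that $\cR(g_\infty)=S$ for every metric $g_\infty$ of type $(P,m)$.
\end{prop}

\subsection{The polynomial}
Put $\Sigma=\{2+1/\delta:\delta\in S\}$. If $\Sigma$ is $\emptyset$, $\{3\}$ or $\{4\}$, take $m=4$ and $P=-x^4$, $x^3$ or $x^4$ respectively. Lemmas \ref{lemm:exp} and \ref{lemm:AS} settle these cases.

Otherwise let $p=3$ if $3\in\Sigma$, and $p=4$ if not. By (1) and (2), each $\ell\in\Sigma\setminus\{p\}$ can be written as
\[
\ell=p+\beta,\qquad\beta=\frac r{r-s}\geq1,
\]
with $(r,s)=(1,0)$ if $\beta=1$, and with integers $1\leq s<r$ if $\beta>1$. For each such $\ell$ we introduce a separate \emph{block} of variables $y_0,\dots,y_{r-1}$, and we set $y_j=0$ for $j\geq r$. Let $\by$ be the list of the variables of all blocks, and let $l(\by)$ be the sum of their variables $y_0$. Let $Q(\by)$ be the vector whose entries are
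\begin{itemize}
\item the forms $y_iy_j-y_0y_{i+j}$ with $1\leq i,j<r$, for each block;
\item all products of two variables from different blocks;
\item the zero form, so that $Q$ has at least one entry.
\end{itemize}
Define
\[
P_p=\begin{cases}
\mu\cdot Q+l|\mu|^2&\text{if }p=3,\\
-|Q|^2&\text{if }p=4\notin\Sigma,\\
-|Q|^2-\mu^2|\by|^2+\mu^4&\text{if }p=4\in\Sigma.
\end{cases}
\]
Here $\mu$ is a new vector variable in the first case, is absent in the second, and is a scalar in the third. With $z=(\by,\mu)$ and an even integer $m>\max\Sigma$, put
\[
P=P_p+\sum_{\text{blocks}}y_0^{p-1}y_s^2-|z|^m .
\]
Note that $P_p$ takes a positive value if and only if $p\in\Sigma$.

Call the $y_0$-axis of a block an \emph{axis}. If $Q=0$, then at most one block is nonzero. In that block $y_0\neq0$, and $y_j/y_0=(y_1/y_0)^j$ for $j\leq r$, so $y_1=0$. Thus $Q$ vanishes only on the axes.

It follows that \emph{all critical points of $P_p$ lie on the axes}. For $p=4$, the equation $\by\cdot\nabla_{\by}P_4=0$ gives $Q=0$ and $\mu\by=0$, and then $\partial_\mu P_4=0$ gives $\mu=0$. For $p=3$ we have $Q+2l\mu=0$ and $2\mu\cdot Q+l|\mu|^2=0$, whence $l\mu=0$ and $Q=0$. If $\mu\neq0$, then $l=0$, so $\by=0$, and $\nabla_{\by}P_3=|\mu|^2\nabla l\neq0$.

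\subsection{A normal form near an axis}
From now on $f$ is a smooth function with $f=P+O(|z|^{m+1})$. (The constant $c$ in Definition \ref{defi:type} can be absorbed in $B$.) Fix a block and put $x=y_0$. If $r\geq2$, put $Y=y_1/x$. Let $V$ consist of the quantities $V_j=y_j/x-Y^j$ with $2\leq j<r$, together with the variables outside the block divided by $x$. If $r=1$ there is no variable $Y$. Then $f=x^p\Phi(x,Y,V)$ with $\Phi$ smooth near the origin.

\begin{lemm}\label{lemm:normal}
After a smooth change of the coordinates $V$, depending on $(x,Y)$ and fixing the origin,
\[
\Phi=\tfrac12V\cdot JV+\varphi,\qquad
\varphi=\begin{cases}xa_1&\text{if }r=1,\\ xY^{2s}a_1-Y^{2r}a_2-x^{m-p}a_3&\text{if }r\geq2.\end{cases}
\]
Here $J$ is a constant invertible symmetric matrix, and the $a_i$ are smooth positive functions of $(x,Y)$.
\end{lemm}

\begin{proof}
Write $\Phi=\Phi_0+x\Phi_1-x^{m-p}\rho$, where $\Phi_0$ and $\Phi_1$ are polynomials in $(Y,V)$, and $\rho$ is smooth and positive. Suppose $r\geq2$, and let $V'$ be the part of $V$ that comes from $\by$. At $V'=0$ the vector $Q/x^2$ is divisible by $Y^r$. With $V_1=0$, its entries include $YV_j-V_{j+1}$ for $1\leq j<r-1$, the entry $Y^r+YV_{r-1}$, and the components of $V'$ from other blocks. Hence
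\[
|Q/x^2|^2\asymp|V'|^2+Y^{2r}.
\]
Eliminating $\mu/x$ from $\Phi_0$ leaves $-|Q/x^2|^2$ times a smooth positive function. So $\partial_V^2\Phi_0(0)$ is invertible, and the critical value of $\Phi_0(Y,\cdot)$ has the form $-Y^{2r}a_2$. The Morse lemma with parameters gives the normal form, with $\varphi$ the critical value of $\Phi(x,Y,\cdot)$.

To compute $\varphi$, let $\tilde V(x,Y)$ be the critical point of $\Phi_0+x\Phi_1$. The polynomial $\Phi_1$ equals $(Y^s+V_s)^2$ plus terms of degree at least two in $V$. As $r>s$, the $V$-gradient of $\Phi_0+x\Phi_1$ at $V=0$ is $Y^s$ times a smooth function vanishing at the origin. The same is then true of $\tilde V$. Therefore the $x$-derivative of the critical value, which is $\Phi_1(Y,\tilde V)$, is $Y^{2s}$ times a smooth positive function. Integration in $x$ gives the term $xY^{2s}a_1$. Likewise, differentiating the critical value of $\Phi_0+x\Phi_1-tx^{m-p}\rho$ in $t\in[0,1]$ gives the term $-x^{m-p}a_3$.

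If $r=1$, then $\Phi_0$ has a nondegenerate critical point with value $0$ at $V=0$, and $\Phi_1(0)=1$. The claim follows in the same way.
\end{proof}

\begin{lemm}\label{lemm:only}
Every critical exponent of $f$ belongs to $\Sigma$.
\end{lemm}

\begin{proof}
Let $z_j\to0$ be a sequence for the critical exponent $p+\beta'$. Clearly $\beta'\geq0$. If $\beta'=0$, then $P_p$ takes a positive value, so $p\in\Sigma$.

If $\beta'>0$, a subsequence of $z_j/|z_j|$ tends to a critical point of $P_p$, and so to an axis. We use Lemma \ref{lemm:normal} there, and assume that $x$ has a fixed sign. Along the sequence $Y\to0$ and $|V|+|\partial_Y\varphi|\lesssim|x|^{\beta'}$, and hence $(\sgn x)^p\varphi\asymp|x|^{\beta'}$. If $r=1$, this gives $\beta'=1=\beta$.

If $r\geq2$, let $A_1,A_2,A_3$ be the absolute values of the three terms of $\varphi$. Since $Y\partial_Y\varphi=o(|\varphi|)$,
\begin{equation}\label{eq:balance}
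(\sgn x)\,sA_1-rA_2=o(A_1+A_2+A_3).
\end{equation}
If $x<0$ and $p=4$, then $\varphi<0$, which is impossible. If $x<0$ and $p=3$, then $A_1+A_2-A_3=-\varphi>0$, which contradicts \eqref{eq:balance}. So $x>0$ and $\varphi=A_1-A_2-A_3>0$. Now \eqref{eq:balance} gives $A_2=(s/r+o(1))A_1$. Thus $Y^{2r-2s}\asymp x$, $A_1\asymp x^\beta$ and $A_3=o(A_1)$. It follows that $\varphi\asymp x^\beta$ and $\beta'=\beta$.
\end{proof}

\subsection{Construction of the slow trajectories}

\begin{lemm}\label{lemm:exist}
For each $\ell\in\Sigma\setminus\{p\}$, any $C^1$ equation of the form \eqref{eq:ODE} for $f$ has a solution with $|z(t)|\asymp t^{-1/(\ell-2)}$.
\end{lemm}

\begin{proof}
Take the coordinates of Lemma \ref{lemm:normal} for the block of $\ell$. For $x>0$ put $y=xY$ and $v=xV$. The Jacobian of $z\mapsto(x,y,v)$ tends to an invertible matrix as $(x,Y,V)\to0$. In this limit, therefore, the equation keeps the form \eqref{eq:ODE} in the coordinates $(x,y,v)$, with another positive definite matrix $B=(B_{ij})_{0\leq i,j\leq2}$ in block form. Moreover
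\[
f=\tfrac12x^{p-2}v\cdot Jv+x^p\varphi(x,y/x).
\]

Suppose $r\geq2$ and put $\gamma=\frac1{2r-2s}$. Then $\varphi(x,x^\gamma\theta)=x^\beta W(x^\gamma,\theta)$, where $W$ is smooth and $W(0,\theta)=a_1(0)\theta^{2s}-a_2(0)\theta^{2r}$. The last function has a maximum at a point $\theta_0>0$, with value $W_0>0$ and second derivative $-\kappa<0$. Let $\theta_*(x^\gamma)$ be the nearby critical point of $W(x^\gamma,\cdot)$. Define $\eta$ and $\zeta$ by
\[
y=x^{1+\gamma}\big(\theta_*(x^\gamma)+x^\gamma\eta\big),\qquad Jv=x^{1+\beta}\zeta .
\]
As $x\to0$ with $\eta$ and $\zeta$ bounded, $\nabla f=x^{\ell-1}\big((\ell W_0,-\kappa\eta,\zeta)+o(1)\big)$. Put $(\omega_0,\omega_1,\omega_2)=B(\ell W_0,-\kappa\eta,\zeta)$. The equation becomes
\[
x'=-x^{\ell-1}(\omega_0+o(1)),\quad\eta'=-x^{\ell-2-2\gamma}(\omega_1+o(1)),\quad\zeta'=-x^{p-2}(J\omega_2+o(1)).
\]

We use $(\eta,\omega_2)$ as coordinates in place of $(\eta,\zeta)$. The Schur complement $B_{11}-B_{12}B_{22}^{-1}B_{21}$ is positive, so $\omega_1=-\kappa'(\eta-\eta_*)+O(|\omega_2|)$ for some constants $\kappa'>0$ and $\eta_*$. Since $\beta=2r\gamma>2\gamma$, we have $\eta'=o(x^{p-2})$. Thus
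\[
\eta'=x^{\ell-2-2\gamma}\big(\kappa'(\eta-\eta_*)+O(|\omega_2|)+o(1)\big),\qquad\omega_2'=-x^{p-2}\big(B_{22}J\omega_2+o(1)\big).
\]
At $(\eta,\omega_2)=(\eta_*,0)$ we have $\omega_1=0$, and positivity of $B$ then gives $\omega_0>0$. The matrix $B_{22}J$ is diagonalizable with real nonzero eigenvalues. Let $\omega_{2,i}$ be the components of $\omega_2$ in an eigenbasis, and consider the tube
\[
0<x\leq x_0,\qquad|\eta-\eta_*|\leq\eps,\qquad|\omega_{2,i}|\leq\eps^2 .
\]
Choose first $\eps$ and then $x_0$ small. Then $-x'\asymp x^{\ell-1}$ in the tube, and on each pair of opposite lateral faces the flow points either strictly inwards or strictly outwards.

We conclude by Wa\.zewski's argument. Consider the initial points with $x=x_0$ whose inward coordinates are at their central values. They form a box in the outward coordinates. If all their trajectories left the tube, the exit point would define a continuous retraction of this box onto its boundary, which is impossible. So some trajectory remains in the tube, and along it $|z|\asymp x\asymp t^{-1/(\ell-2)}$.

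For $r=1$, omit $y$, $\eta$ and $\omega_1$, and take $W_0=a_1(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Lemmas \ref{lemm:exp} and \ref{lemm:only} give $\cR(g_\infty)\subset S$. Lemmas \ref{lemm:center} and \ref{lemm:exist}, together with Lemma \ref{lemm:AS} when $p\in\Sigma$, give the other inclusion.
\end{proof}

\section{Metrics of prescribed type}\label{sec:metrics}

In this section a \emph{family} is indexed by a point $a$ of a fixed compact metric space $D$, and depends continuously on $a$ in the $C^\infty$ topology. Fix a family of metrics $g_a$ with $L_{g_a}>0$, all equal to the Euclidean metric on a coordinate ball $\BB$. If $n\geq25$, fix also a neighborhood $\cU$ of $0$ in the space of smooth symmetric $2$-tensors. A \emph{modification} is a family of metrics $\tilde g_a$ such that $\tilde g_a-g_a$ is supported in $\BB$ and, if $n\geq25$, lies in $\cU$.

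\begin{defi}
A family $f_a\in C^\infty(\Omega)$ is \emph{attainable} if the following holds. For all $\Omega'\Subset\Omega$, $m\geq0$ and $\eps>0$, there are a modification $\tilde g_a$, a family of reductions of $E_{\tilde g_a}$ over $\Omega'$, and a constant $c>0$, such that the reduced functions $\tilde f_a$ satisfy $\|\nabla(c\tilde f_a-f_a)\|_{C^m(\Omega')}<\eps$ for every $a$.
\end{defi}

Attainability is preserved by changes of coordinates, by adding constants, by multiplying by a positive constant, and by $C^\infty_{\mathrm{loc}}$ limits that are uniform in $a$. By (R3) and the implicit function theorem, it is also preserved by elimination of variables. Our aim is the following.

\begin{prop}\label{prop:attain}
Every family of polynomials of bounded degree on $\RR^k$ is attainable.
\end{prop}

\subsection{Interacting bubbles}
For $z=(\xi,\eps)\in\RR^n\times(0,\infty)$ let
\[
U_z(x)=\Big(\frac{\sqrt{n(n-2)}\,\eps}{\eps^2+|x-\xi|^2}\Big)^{\frac{n-2}2},\qquad q=\eps^{\frac{n-2}2}.
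\]
Then $-\Delta U_z=U_z^{N-1}$, and $\int U_z^{N-1}=\kappa q$ for a constant $\kappa>0$. The kernel of $-\Delta-(N-1)U_z^{N-2}$ in $\dot H^1(\RR^n)$ is spanned by the derivatives $\partial_\alpha U_z$ with respect to $z$; see \cite{Rey}.

We now describe the perturbations, which we call \emph{seeds}, and their energies $\cF$. If $n\leq24$, a seed is a function $A\in C_c^\infty(\RR^n)$, and
\[
\cF(z)=-\frac{c_n}4\int_{\RR^n}A^2U_z^2 .
\]
If $n\geq25$, a seed is a symmetric matrix $H$ of polynomials of degree at most $8$ with $H_{kk}=0$, $\partial_kH_{kl}=0$ and $x_kH_{kl}=0$ (summing over repeated indices). Following \cite{Br08,BM}, we put
\begin{equation}\label{eq:F}
\cF(z)=\int_{\RR^n}\Big(\frac14|H\nabla U_z|^2-\frac{c_n}8|\partial H|^2U_z^2+\frac12\zeta_zH_{kl}\partial_k\partial_lU_z\Big),
\end{equation}
where $\zeta_z\in\dot H^1$ solves $-\Delta\zeta_z-(N-1)U_z^{N-2}\zeta_z=-H_{kl}\partial_k\partial_lU_z$. To see that this makes sense, recall from \cite[\S3]{BM} that $\partial_kU_z\partial_lU_z-c_n\partial_k\partial_l(U_z^2)$ is a multiple of $\delta_{kl}$. Hence
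\begin{equation}\label{eq:TT}
\int h_{kl}\partial_kU_z\partial_lU_z=0
\end{equation}
for $h=H$, and for every compactly supported $h$ that is trace-free and divergence-free. Differentiating in $z$ shows that $H_{kl}\partial_k\partial_lU_z$ is orthogonal to the kernel. So $\zeta_z$ exists, and \eqref{eq:F} does not depend on its choice. In both cases $\cF$ is quadratic in the seed.

The next two propositions are proved in the appendices.

\begin{prop}\label{prop:energy}
Let $p_1,\dots,p_K\in\BB$ be distinct, and let $z^0\in(\RR^n\times(0,\infty))^K$. For $i\neq j$ let $G_{ij}^a$ be the Green function of $L_{g_a}$ at $(p_i,p_j)$, and let $G^a_{ii}$ be its regular part at $(p_i,p_i)$. There is a neighborhood $\Omega$ of $z^0$ with the following property. For any $K$ families of seeds in a finite-dimensional space, with energies $\cF_{i,a}$, the functions
\begin{equation}\label{eq:limit}
\sum_i\cF_{i,a}(z_i)-\frac{\kappa^2}2\sum_{i,j}G^a_{ij}q_iq_j
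\end{equation}
are real analytic and form an attainable family on $\Omega$.
\end{prop}

\begin{prop}\label{prop:fold}
There are $\eps_*>0$ and seeds depending smoothly on $b$ near $0\in\RR^2$, in a finite-dimensional space, whose energies $\cF_b$ have these properties:
\begin{enumerate}
\item $\cF_b$ is even in $\xi$, and $\partial_\xi^2\cF_0(0,\eps_*)$ is positive definite;
\item the functions $\phi_b(q)=\cF_b(0,\eps)$ satisfy $(\phi_b'(q_*),\phi_b''(q_*))=b$ and $\phi_0'''(q_*)\neq0$, where $q_*=\eps_*^{(n-2)/2}$.
\end{enumerate}
\end{prop}

Below, a \emph{cubic} is a polynomial of degree at most three.

\begin{lemm}\label{lemm:mono}
Let $t_1,\dots,t_K\in\RR$ be distinct, and let $k_i(Y)=\alpha_iY+\beta_iY^2+\gamma_iY^3$ be families of cubics with $\gamma_i>0$. Then $\sum_ik_i(Y_i)-\sum_{i<j}|t_i-t_j|^{2-n}Y_iY_j$ is attainable on $\RR^K$.
\end{lemm}

\begin{proof}
We suppress $a$. Fix distinct points $p_i\in\BB$ and put $\theta=\sgn\phi_0'''(q_*)$. For small $s>0$ set
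\[
w_i=\frac{6\gamma_i}{s|\phi_0'''(q_*)|},\qquad b_i=\frac1{w_i}\Big(\kappa^2q_*\sum_jG_{ij}+\theta s\alpha_i,\ \kappa^2G_{ii}+2\beta_i\Big)=O(s).
\]
Apply Proposition \ref{prop:energy} with $z_i^0=(0,\eps_*)$, using $\sqrt{w_i}$ times the seed with parameter $b_i$. By Proposition \ref{prop:fold}(1) we can eliminate the variables $\xi_i$, at $\xi_i=0$. So
\[
\sum_iw_i\phi_{b_i}(q_i)-\frac{\kappa^2}2\sum_{i,j}G_{ij}q_iq_j
\]
is attainable on a neighborhood of $(q_*,\dots,q_*)$ that does not depend on $s$. Substitute $q_i=q_*+\theta sY_i$, subtract the constant term and divide by $s^2$. By Taylor's theorem, the result converges in $C^\infty_{\mathrm{loc}}(\RR^K)$ as $s\to0$ to
\[
\sum_ik_i(Y_i)-\kappa^2\sum_{i<j}G_{ij}Y_iY_j .
\]
Now take $p_i=(\rho t_i,0,\dots,0)$, with the origin at the center of $\BB$. As $\rho\to0$, the numbers $\rho^{n-2}G_{ij}$ with $i\ne j$ tend to a fixed positive multiple of $|t_i-t_j|^{2-n}$, uniformly in $a$. Since the $k_i$ may be rescaled at will, the lemma follows.
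\end{proof}

\subsection{Multipoles}
A \emph{multipole} is a nonzero real distribution on $\RR$ supported at one point. For distributions with disjoint compact supports, let $\langle\mu,\nu\rangle$ be the value of $\mu\otimes\nu$ on the kernel $|t-t'|^{2-n}$.

\begin{lemm}\label{lemm:multi}
For any multipoles $\mu_1,\dots,\mu_K$ at distinct points and any families of cubics $k_i$, the following family is attainable:
\begin{equation}\label{eq:multi}
\sum_ik_i(Y_i)-\sum_{i<j}\langle\mu_i,\mu_j\rangle Y_iY_j .
\end{equation}
\end{lemm}

\begin{proof}
Replacing $Y_i$ by $c_iY_i$ in Lemma \ref{lemm:mono} gives the \emph{initial case}: $\mu_i=c_i\delta_{t_i}$, and the coefficient of $Y^3$ in $k_i$ has the sign of $c_i$.

We split a multipole $\mu$ of order $d$ at $t$ into multipoles $\mu^-$ at $t$ and $\mu^+$ at $t+h$, for small $h>0$. Let $T_h$ be translation by $h$. If $d=0$, put $\mu^-=2\mu$ and $\mu^+=-T_h\mu$. If $d\geq1$, write $\mu=c\delta_t-\nu'$ with $\nu$ of order $d-1$, and put $\mu^-=c\delta_t-\nu/h$ and $\mu^+=T_h\nu/h$. In both cases $\Gamma=\langle\mu^-,\mu^+\rangle$ satisfies $|\Gamma|\asymp h^{2-n-2d}$. Hence, as $h\to0$,
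\begin{equation}\label{eq:split}
\mu^-+\mu^+\to\mu,\qquad|\Gamma|\to\infty,\qquad|\Gamma|^{-1/2}\mu^+\to0 .
\end{equation}

Split every $\mu_i$, and write $k_i=k_i^-+k_i^+$. Consider the function \eqref{eq:multi} for the $2K$ multipoles $\mu_i^\pm$, with variables $Y_i^\pm$ and cubics $k_i^\pm(Y)+\frac12\Gamma_iY^2$. The terms involving $\Gamma_i$ add up to $\frac12\Gamma_i(Y_i^+-Y_i^-)^2$. Substitute $Y_i^-=Y_i$ and $Y_i^+=Y_i+|\Gamma_i|^{-1/2}X_i$. By \eqref{eq:split}, the function converges to \eqref{eq:multi} plus $\frac12\sum\pm X_i^2$, and the $X_i$ can be eliminated. So it suffices that the split system be attainable.

Suppose all $\mu_i=c_i\delta_{t_i}$ have order zero. Taking $k_i^+=-Cc_iY^3$ with $C$ large puts the split system in the initial case. If the maximal order is positive, splitting lowers it. The lemma follows by induction on the maximal order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:attain}]
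First, the numbers $\langle\mu_i,\mu_j\rangle$ with $i<j$ can be prescribed arbitrarily. Indeed, suppose $\mu_1,\dots,\mu_{j-1}$ have been chosen at the points $1,\dots,j-1$. On $t>j-1$ the functions $\langle\mu_i,\delta_t\rangle$ are nonzero rational functions, each with its only pole at $i$, so they are linearly independent. Then so are their jets of some finite order at $t=j$. The linear equations for $\mu_j$ therefore have an infinite-dimensional affine space of solutions supported at $j$, and we pick a nonzero one. By Lemma \ref{lemm:multi}, any fixed quadratic form plus any family $\sum k_i(Y_i)$ of cubics is attainable.

Next, fix linear forms $l_i$ on $\RR^d$ whose powers of degree at most three span the cubics. Any family of cubics on $\RR^d$ can then be written as $\sum k_i(l_i(v))$. It arises from
\[
\sum_ik_i(Y_i)+\sum_iX_i\big(Y_i-l_i(v)\big)
\]
by eliminating $(X,Y)$, so it is attainable.

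Finally we lower the degree by adding variables, a device familiar from \cite{BCW}. Consider a family $\sum_{1\leq|\alpha|\leq m}c_\alpha x^\alpha$. For each multi-index $\alpha$ with $2\leq|\alpha|\leq m$, take new variables $y_\alpha,X_\alpha$ and an index $i(\alpha)$ with $\alpha_{i(\alpha)}>0$. With $y_{e_i}=x_i$, form the family of cubics
\[
\sum_{|\alpha|\geq1}c_\alpha y_\alpha+\sum_{|\alpha|\geq2}X_\alpha\big(y_\alpha-x_{i(\alpha)}y_{\alpha-e_{i(\alpha)}}\big).
\]
For fixed $x$ this has a unique critical point, at which $y_\alpha=x^\alpha$. The point is nondegenerate because the mixed Hessian in $(X,y)$ is unipotent and the function is affine in $X$. Eliminating the new variables gives the desired family.
\end{proof}

\subsection{Removing the error}

\begin{proof}[Proof of Theorem \ref{theo:jets}]
Start with a metric of positive scalar curvature. In normal coordinates at a point, cut off its difference from the Euclidean metric on a ball of radius $\rho$. As $\rho\to0$ the new metrics converge uniformly, with bounded curvature, and differ from the old one only on a shrinking ball. By the Sobolev inequality their conformal Laplacians are eventually positive. This gives a metric $g^0$ with $L_{g^0}>0$ that is Euclidean on a ball. Choose disjoint balls $\BB_1,\BB_2,\dots$ inside that ball.

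Let $(P_j,m_j)$ be the given types; there is only one if $n\leq24$. Consider the polynomials of degree at most $m_j$ in the variables of $P_j$ with no constant term. Let $D_j$ be the closed unit ball of some norm on this space, and let $D=\prod D_j$.

Starting from $g_a^0=g^0$, we construct families $g_a^j$, $a\in D$, inductively. Apply Proposition \ref{prop:attain} to the metrics $g_a^{j-1}$, the ball $\BB_j$ and the polynomials $P_j+a_j$. We get a modification $g^j_a$, reduced functions $f_{j,a}$ near $0$, and $c_j>0$, such that the Taylor polynomial $T_j(a)$ of degree $m_j$ of $c_j(f_{j,a}-f_{j,a}(0))$ satisfies
\[
\|T_j(a)-P_j-a_j\|<\tfrac12 .
\]
By (R2), these reductions persist for every family sufficiently close to $g_a^j$ in $C^\infty$, and the inequality persists with $1$ in place of $\frac12$. If $n\geq25$, all later modifications can be made as small as we wish. We choose them so that positivity of the conformal Laplacian is kept, and so that $g^j_a$ converges in $C^\infty$, uniformly in $a$, to a family of metrics $g_a$ that is sufficiently close to each $g_a^j$.

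Now let $T_j(a)$ refer to $g_a$. The map $a\mapsto(P_j+a_j-T_j(a))_j$ is a continuous self-map of the compact convex set $D$. By the Schauder--Tychonoff theorem it has a fixed point $a$, and there $T_j(a)=P_j$ for all $j$. In particular $0$ is a critical point of each reduced function. By \eqref{eq:grad}, it gives a smooth metric of scalar curvature $1/c_n$ in $[g_a]$, and this metric has type $(P_j,m_j)$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{theo:rates} and of Theorem \ref{theo:class}(2)]
The first follows from Proposition \ref{prop:poly} and Theorem \ref{theo:jets}. For the second, realize in one conformal class the countably many types that Proposition \ref{prop:poly} assigns to the sets $\{1,\delta\}$ with $\delta\in\QQ\cap(0,\frac12]$. No further rates occur, by Theorem \ref{theo:rates}.
\end{proof}

\appendix

\section{The energy of several bubbles}\label{app:energy}

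Here we prove Proposition \ref{prop:energy}. To obtain convergence of all derivatives, we let $z$ range over a \emph{complex} ball $|z-z^0|<\eps_0$, extending $U_z$ and $E_g$ holomorphically. The small radius $\eps_0$ will not depend on the seeds. We suppress $a$: all bounds are uniform in $a$, and all limits hold along convergent sequences of parameters. Put
\[
\tau=\lambda^{\frac{n-2}2},\qquad N'=\frac{2n}{n+2},
\]
and let $\lambda\to0$. To \emph{rescale} a function about $p_i$ means to restrict it to a fixed ball about $p_i$, substitute $x=p_i+\lambda y$, and multiply by the power of $\lambda$ that preserves the norm in question.

\subsection*{The approximate solution}
Let $B_i$ be balls about $p_i$ whose triples $3B_i$ are disjoint and compactly contained in $\BB$. Let $\chi_i$ be cutoffs supported in $3B_i$ and equal to $1$ on $2B_i$. Put
\[
U_i(x)=\tau^{-1}U_{z_i}\Big(\frac{x-p_i}\lambda\Big),\qquad W=W_z=L_g^{-1}\sum_i\chi_iU_i^{N-1},\qquad w=W_{z^0}.
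\]
The Green function is positive and comparable to $d(x,y)^{2-n}$, and $\tau^{-1}U_i^{N-1}\to\kappa q_i\delta_{p_i}$. This gives the following facts.
\begin{itemize}
\item $|W/w-1|\lesssim\eps_0$. Also $w\asymp|U_i|$ on $3B_i$, and $w\asymp\tau$ outside $\bigcup B_i$.
\item On $2B_i$ we have $W=U_i+\tau\psi_i$, where $\psi_i$ is harmonic and uniformly bounded, and $\psi_i(p_i)\to\kappa\sum_jG_{ij}q_j$.
\end{itemize}
Since $w$ is bounded in $L^N$ and tends to $0$ almost everywhere, $w^{N-2}\to0$ in $L^{N'}$. Consequently
\begin{equation}\label{eq:res}
|L_gW-W^{N-1}|\lesssim\tau w^{N-2}\lesssim w^{N-1},\qquad\|L_gW-W^{N-1}\|_{L^{N'}}=o(\tau).
\end{equation}
On $B_i$ we have $W^N=U_i^N+N\tau U_i^{N-1}\psi_i+O(\tau^2w^{N-2})$, and the rest of $M$ contributes $O(\tau^N)$ to the energy. With $e_0=\frac Kn\int U_{(0,1)}^N$, we obtain
\begin{equation}\label{eq:EW}
E_g(W)=e_0-\frac\tau2\sum_i\int_{B_i}U_i^{N-1}\psi_i+o(\tau^2)=e_0-\frac{\kappa^2\tau^2}2\sum_{i,j}G_{ij}q_iq_j+o(\tau^2).
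\end{equation}

\subsection*{The modification}
We put $\tilde g=\exp h$ on each $B_i$, where $h$ is trace-free and compactly supported in $B_i$, and $\tilde g=g$ elsewhere. The volume form is unchanged. Write $L=L_{\tilde g}=L_g+T$. We will arrange the following.
\begin{enumerate}
\item[(i)] $\tilde g\to g$ uniformly, $R_{\tilde g}\to R_g$ in $L^{n/2}$, and $w^{1-N}TW\to0$ uniformly.
\item[(ii)] The function $\tau^{-1}TW$, rescaled about $p_i$, converges in $L^{N'}$. The limit $e_i$ is $0$ if $n\leq24$. If $n\geq25$ it is $H_{kl}\partial_k\partial_lU_{z_i}$, with $H$ the $i$-th seed.
\item[(iii)] $\frac12\tau^{-2}\int_{B_i}WTW$ converges to $\cF_i(z_i)$, with the last term of \eqref{eq:F} omitted if $n\geq25$.
\end{enumerate}

If $n\geq25$, take $h=\tau\chi H((x-p_i)/\lambda)$, where $\chi$ is a fixed radial cutoff equal to $1$ near $p_i$. Then $h$ is divergence-free. Every derivative of $h$ is $O(\tau\lambda^{-8})$, so $\tilde g\to g$ in $C^\infty$, and $\tilde g-g\in\cU$ for small $\lambda$. By \cite[Proposition 4]{BM},
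\[
R_{\tilde g}=-\tfrac14|\partial h|^2+O\big(|h|^2|\partial^2h|+|h||\partial h|^2\big).
\]
Let $d=\lambda+|x-p_i|$. For $j\leq2$ we have $|\partial^jh|\lesssim\tau\lambda^{-8}d^{8-j}$ and $|\partial^jW|\lesssim d^{-j}w$. Therefore
\[
|TW|\lesssim\tau\lambda^{-8}d^6w,\qquad TW-h_{kl}\partial_k\partial_lW=o(\tau\lambda^{-8}d^6w).
\]
As $w^{N-2}\asymp\lambda^2d^{-4}$ and $\tau\lambda^{-10}\to0$, this gives (i). Property (ii) follows by dominated convergence, since $(1+|y|)^{8-n}\in L^{N'}$. By \eqref{eq:TT}, the part of $\int WTW$ that is linear in $h$ is
\[
-\int h_{kl}\partial_kW\partial_lW=O\Big(\tau\|h\|_{L^\infty}\big(\|\nabla U_i\|_{L^1(B_i)}+\tau\big)\Big)=o(\tau^2).
\]
The quadratic part is $\int\frac12h_{kj}h_{lj}\partial_kW\partial_lW-\frac{c_n}4|\partial h|^2W^2$. After rescaling and division by $\tau^2$, its integrand is bounded by a multiple of the integrable function $(1+|y|)^{18-2n}$. The remaining terms are $O(\tau^2\|h\|_{L^\infty})$. This gives (iii).

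If $n\leq24$, we lower the scalar curvature by a rapid oscillation, in the spirit of \cite{Loh}. Put $\tilde A=\tau\lambda^{-1}A((x-p_i)/\lambda)$, with $A$ the $i$-th seed, and
\[
h=\omega^{-1}\tilde A\,\big(\cos(\omega x_1)(dx_2^2-dx_3^2)+2\sin(\omega x_1)\,dx_2dx_3\big).
\]
Let $\omega\to\infty$ with $\lambda$ fixed. The level sets of $x_1$ are equidistant and minimal. Their intrinsic curvature is $O(\omega^{-1})$, and their second fundamental form has squared norm $\frac12\tilde A^2+O(\omega^{-1})$. By the Gauss and Riccati equations, $R_{\tilde g}=-\frac12\tilde A^2+O(\omega^{-1})$. Also $\partial_k\tilde g^{kl}=O(\omega^{-1})$. So the coefficients of $T$ converge uniformly to those of multiplication by $-\frac{c_n}2\tilde A^2$. Since $\tilde A^2\lesssim\tau^2w^{N-2}$, properties (i)--(iii) hold once $\omega=\omega(\lambda)$ is large enough.

\subsection*{The linear problem}
Let $Z_\alpha$ run over the functions $\chi_iU_i^{N-2}\partial_\alpha U_i$ at $z=z^0$, where $\partial_\alpha$ is a derivative in $z_i$. Then $|Z_\alpha|\lesssim w^{N-1}$. Put $\cH=\{\phi\in H^1:\int Z_\alpha\phi=0\text{ for all }\alpha\}$. We claim that for small $\lambda$ the problem
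\begin{equation}\label{eq:lin}
L\phi-(N-1)w^{N-2}\phi=e+\sum\theta_\alpha Z_\alpha,\qquad\phi\in\cH,
\end{equation}
has a unique solution $(\phi,\theta)$, and that
\begin{equation}\label{eq:linest}
\|\phi\|_{H^1}+|\theta|\leq C\|e\|_{L^{N'}},\qquad\|\phi/w\|_{L^\infty}\leq C\|w^{1-N}e\|_{L^n(w^NdV)}.
\end{equation}

Suppose the first estimate fails. The $Z_\alpha$ are uniformly independent in $H^{-1}$, so there is a sequence with $\|\phi\|_{H^1}=1$, $\|e\|_{L^{N'}}\to0$ and $\theta$ bounded. A weak limit $\phi_i$ of $\phi$, rescaled about $p_i$, solves
\[
-\Delta\phi_i-(N-1)U^{N-2}\phi_i=\sum\theta_\alpha U^{N-2}\partial_\alpha U,\qquad U=U_{z_i^0}.
\]
Pairing with the functions $\partial_\alpha U$ shows that the limiting $\theta$ vanishes. Then $\phi_i$ lies in the kernel, and the orthogonality conditions give $\phi_i=0$. Hence $\int w^{N-2}\phi^2\to0$. Testing \eqref{eq:lin} with $\phi$ gives $\int\phi L\phi\to0$, which contradicts (i) and $L_g>0$. This proves the first estimate, and solvability follows by the Fredholm alternative.

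For the second estimate, put $\hat g=w^{N-2}\tilde g$. By (i) and \eqref{eq:res}, this metric has bounded volume and bounded scalar curvature, and its Yamabe constant has a positive lower bound. So it satisfies a uniform Sobolev inequality. The function $v=\phi/w$ solves $L_{\hat g}v-(N-1)v=w^{1-N}(e+\sum\theta_\alpha Z_\alpha)$. Moser iteration and the first estimate give the claim. Both arguments use the modification only through (i), so $C$ does not depend on the seeds.

\subsection*{The nonlinear problem}
Put $e=LW-W^{N-1}$. By \eqref{eq:res}, (i) and (ii), we have $|e|\lesssim w^{N-1}$ and
\[
\|w^{1-N}e\|_{L^{N'}(w^NdV)}=\|e\|_{L^{N'}}=O(\tau).
\]
Hence $w^{1-N}e\to0$ in $L^n(w^NdV)$. We seek $\phi\in\cH$ such that $\nabla E_{\tilde g}(W+\phi)$ lies in the span of the $Z_\alpha$. This is \eqref{eq:lin} with $e$ replaced by $-e+\mathcal N(\phi)$, where
\[
\mathcal N(\phi)=(W+\phi)^{N-1}-W^{N-1}-(N-1)w^{N-2}\phi .
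\]
For $|\phi|\leq\eps_0w$, the pointwise derivative of $\mathcal N$ is $O(\eps_0w^{N-2})$. If $\eps_0$ is small, \eqref{eq:linest} and the contraction principle give a unique solution $\phi_z$ with $|\phi_z|\leq\eps_0w$. It is holomorphic in $z$, continuous in $a$, and satisfies
\[
\|\phi_z/w\|_{L^\infty}\to0,\qquad\|\phi_z\|_{H^1}+|\theta|=O(\tau).
\]

For real $z$ put $\Psi(z)=W_z+\phi_z$. This is a positive function, and $\Psi$ is smooth into $C^{2,\alpha}$ by elliptic regularity. The Hessian of $E_{\tilde g}$ at $\Psi(z)$ differs from the operator in \eqref{eq:lin} by $O(\eps_0w^{N-2})$, so it is nondegenerate on $\cH$. The derivative of $z\mapsto(\int Z_\alpha W_z)_\alpha$ is within $O(\eps_0)+o(1)$ of a fixed positive definite Gram matrix, so this map is a diffeomorphism onto its image. Let $\pi(u)$ be the preimage of $(\int Z_\alpha u)_\alpha$. Then $(\pi,\Psi)$ is a reduction of $E_{\tilde g}$.

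\subsection*{The reduced function}
We have $\int\phi_z\nabla E_{\tilde g}(W+\phi_z)=0$. The trapezoid rule therefore gives, for complex $z$,
\[
E_{\tilde g}(W+\phi_z)=E_g(W)+\frac12\int WTW+\frac12\int e\phi_z+O\Big(\int w^{N-3}|\phi_z|^3\Big).
\]
The last term is $o(\tau^2)$. By \eqref{eq:EW} and the estimates above, the holomorphic functions $\tau^{-2}(E_{\tilde g}(W+\phi_z)-e_0)$ are uniformly bounded.

For real $z$, let $\zeta$ be a weak limit of $\phi_z/\tau$, rescaled about $p_i$. By \eqref{eq:res} and (ii), it solves $-\Delta\zeta-(N-1)U_{z_i}^{N-2}\zeta=-e_i$ up to a combination of the rescaled limits of the $Z_\alpha$. Pairing with the functions $\partial_\alpha U_{z_i}$ shows that this combination vanishes. So $\frac12\tau^{-2}\int e\phi_z$ tends to $0$ if $n\leq24$, and to the sum over $i$ of the last terms of \eqref{eq:F} if $n\geq25$.

Together with \eqref{eq:EW} and (iii), this shows that our holomorphic functions converge to \eqref{eq:limit} at real points. By the theorems of Montel and Vitali, the limit is analytic and the convergence holds in $C^\infty_{\mathrm{loc}}$. This proves Proposition \ref{prop:energy}.

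\section{Existence of a fold}\label{app:fold}

Here we prove Proposition \ref{prop:fold}. Write $\eps=e^\sigma$ and $I(\sigma)=-\cF(0,e^\sigma)$. Let $\cF^-(z)=-\int\varrho\,U_z^2$, where $\varrho=\frac{c_n}4A^2$ if $n\leq24$, and $\varrho=\frac{c_n}8|\partial H|^2$ if $n\geq25$. In the second case, $x_kH_{kl}=0$ and $H_{kk}=0$ give $H\nabla U_z=O(|\xi|)$ and $H_{kl}\partial_k\partial_lU_z=O(|\xi|^2)$. So the first term of \eqref{eq:F} is nonnegative and vanishes at $\xi=0$, and the third is $O(|\xi|^4)$. In both cases, then,
\[
\cF=\cF^-\quad\text{and}\quad\Delta_\xi\cF\geq\Delta_\xi\cF^-\qquad\text{at }\xi=0 .
\]
As a function of $z$, $U_z(x)^2$ is a power of the Poisson kernel of hyperbolic space. It satisfies $(\partial_\sigma^2-n\partial_\sigma+\eps^2\Delta_\xi)U_z^2=-2(n-2)U_z^2$. Hence
\begin{equation}\label{eq:trace}
\eps^2\Delta_\xi\cF(0,\eps)\geq I''-nI'+2(n-2)I .
\end{equation}

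Our seeds will be invariant under sign changes and cyclic permutations of the coordinates. Then $\cF$ is even in $\xi$, and $\partial_\xi^2\cF(0,\eps)$ is a multiple of the identity. Since $I>0$, inequality \eqref{eq:trace} shows that this multiple is positive wherever $I'=I''=0$. It therefore suffices to find $\sigma_*$ and an invariant seed with
\[
I'(\sigma_*)=I''(\sigma_*)=0,\qquad I'''(\sigma_*)\neq0,
\]
together with a two-parameter invariant deformation on which $(I'(\sigma_*),I''(\sigma_*))$ are local coordinates. These conditions are unaffected by passing from $\sigma$ to $q$.

\subsection*{The case $n\leq24$}
For radial $A$ supported away from the origin,
\[
I(\sigma)=c\int_\RR k(\sigma-s)e^{2s}A(e^s)^2ds,\qquad k=\cosh^{2-n},\quad c>0 .
\]
The functions $k',k'',k'''$ are linearly independent and have integral zero. So the vectors $(k',k'',k''')(s)$ lie in no closed half-space bounded by a plane through the origin, and finitely many of them span $\RR^3$ positively. Approximating point masses, we find radial bump functions $A_1,\dots,A_l$ with disjoint supports whose vectors $(I',I'',I''')(0)$ span $\RR^3$ positively. For $A=\sum\sqrt{t_j}A_j$ this vector is linear in $t$, and it takes the value $(0,0,1)$ at a point with all $t_j>0$. A suitable affine plane through that point is the required deformation.

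\subsection*{The case $n\geq25$}
For $l=1,2,3$, let $b^l_{ij}$ equal $1$ if $i-j\equiv\pm(2l-1)$, equal $-1$ if $i-j\equiv\pm2l$ modulo $n$, and equal $0$ otherwise. Put
\[
H^l=\sum_{i<j}b^l_{ij}(x_idx_j-x_jdx_i)^2 .
\]
The rows of $b^l$ sum to zero, so $H^l_{ik}=W^l_{ipkq}x_px_q$ for a nonzero algebraic Weyl tensor $W^l$. Hence $f(|x|^2)H^l$ is an invariant seed for every cubic $f$. The components of $H^l$ are harmonic quadratic forms. Since the matrices $b^l$ have disjoint supports, the $H^l$ are orthogonal in $L^2$ of the unit sphere, and so are their tangential gradients. For the seed
\[
H=f(|x|^2)H^1+t_1H^2+t_2|x|^2H^3
\]
we therefore have $I=I_f+c_1t_1^2e^{4\sigma}+c_2t_2^2e^{8\sigma}$ with $c_1,c_2>0$. Here $I_f$ is a polynomial in $e^{2\sigma}$, divisible by $e^{4\sigma}$ and positive for all $\sigma$.

The dimension now enters through the results of \cite[\S4]{BM} for $25\leq n\leq51$ and \cite[\S4]{Br08} for $n\geq52$. They provide a polynomial $f$, of degree three and one respectively, such that the energy \eqref{eq:F} of $f(|x|^2)H^1$ has a strict local minimum at a point $(0,\eps)$. For this $f$, the function $k=e^{-4\sigma}I_f'$ takes a negative value. It has a nonnegative limit as $\sigma\to-\infty$, and is positive for large $\sigma$.

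With $s_1=4c_1t_1^2$ and $s_2=8c_2t_2^2$,
\[
I'=e^{4\sigma}\big(k+s_1+s_2e^{4\sigma}\big).
\]
Let $s_2>0$ be a small regular value of $-\frac14e^{-4\sigma}k'$. Then $k+s_2e^{4\sigma}$ attains a negative minimum at a nondegenerate critical point $\sigma_*$. Let $-s_1$ be this minimum, so that $s_1>0$. Now $I'$ has a zero of order exactly two at $\sigma_*$. The map $(s_1,s_2)\mapsto(I'(\sigma_*),I''(\sigma_*))$ is affine and invertible, because $e^{4\sigma}$ and $e^{8\sigma}$ have nonzero Wronskian. This completes the proof of Proposition \ref{prop:fold}.

\end{document}
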